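\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{theorem*}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\Hl}{\mathcal H^1_{\rm loc}}
\newcommand{\CR}{\mathcal R}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\g}{\mathsf g}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}

\title{\bfseries Nonlinear Schrödinger equations with spatial white noise potential at positive density for $d\le2$}
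\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Cauchy problem for nonlinear Schrödinger equations with a spatial white noise potential when the initial data do not decay at infinity. We treat the defocusing cubic equation on $\R$, for all data uniformly locally in $H^s$ with $s>1$, and the renormalized Hartree equation on $\R^2$. The solutions are global, and they are unique in a class of logarithmic growth. The proof controls the energy of the time average of the solution over an interval of length $N^{-2}$, in a ball of radius $N$, for all large $N$ at once. To our knowledge, these are the first global results for such equations with data of infinite mass.
\end{abstract}

\section{Introduction}

This paper is concerned with the defocusing cubic equation
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu=-\Delta u+\xi u+|u|^2u
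\end{equation}
on $\R$ and with the equation
\begin{equation}\label{Hartree}\tag{Hartree}
i\partial_tu=-\Delta u+\xi u+(w*|u|^2)u
\end{equation}
on $\R^2$. Here $\xi$ is a real Gaussian white noise in space. The kernel $w\ge0$ is even, Lipschitz and compactly supported, with $w(0)>0$. We are interested in data with a positive mass per unit volume, such as $u_0=1$. This is the regime in which these equations describe an extended Bose gas in a disordered medium, see \cite{HM}. Mass and energy are then infinite, and there is no finite speed of propagation to localize the problem. Moreover, the operator $H=-\Delta+\xi$ is unbounded from below, and it has to be renormalized when $d=2$.

\medskip

The Cauchy theory with a white noise potential in two dimensions goes back to Debussche and Weber \cite{DW}, who applied the exponential transform of Hairer and Labbé \cite{HL} on the torus. An approach through the operator $H$ was given in \cite{GUZ}, and Strichartz inequalities were obtained in \cite{MZ1}. The plane was treated by Debussche and Martin \cite{DM} and by Debussche, Liu, Tzvetkov and Visciglia \cite{DRTV}, see also \cite{CM} for a logarithmic nonlinearity. Mouzard and Zachhuber \cite{MZ2} constructed energy solutions on $\R^d$ for $d\le3$. In all these results on the full space, the data belong to a weighted $L^2$ space and their decay compensates the growth of the noise.

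\medskip

Data without decay are delicate even when $\xi=0$, since the free flow is unbounded on $L^\infty$. For a long time, global solutions were known under structural assumptions, such as a finite energy relative to a constant \cite{Gerard}, limit periodicity \cite{Oh} or distribution according to an invariant measure \cite{Bourgain}. Dodson, Soffer and Spencer \cite{DSS} studied general bounded data, and obtained global solutions on $\Z$ and, for a regularized nonlinearity, on $\R$. The cubic equation on the line was solved very recently, by Klaus \cite{Klaus} in the modulation space $M^{\infty,1}$ and by Kotani, Wang, Xu and Zhang \cite{KWXZ} in $W^{5,\infty}$. These two results concern the equation without potential, which is completely integrable. We know of no such result with a white noise potential.

\medskip

We write $\rho=|u|^2$ and $V=w*\rho$, where $w$ is the Dirac mass if $d=1$. A solution is called \emph{moderate} if for every $T>0$ there exist $C,\kappa>0$ such that, for $s,t\in[-T,T]$,
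\begin{align}
V(t,x)&\le C\log(e+|x|)&&\text{for almost every }x,\label{mod1}\\
\|u(t)-u(s)\|_{L^2(B(0,N))}&\le CN^{-\kappa}&&\text{if }N\ge1\text{ and }|t-s|\le N^{-2}.\label{mod2}
\end{align}
The second condition limits the fast waves that come from infinity. The notion of solution is given in Definition \ref{def:sol}.

\begin{theorem*}
Almost surely, for every $s>1$ and every $u_0$ with $\sup_x\|u_0\|_{H^s(x,x+1)}<\infty$, equation \eqref{NLS} on $\R$ has a unique global moderate solution with initial data $u_0$.
\end{theorem*}

No adaptation of the data to the noise is needed. The theorem covers constants, plane waves and every function that is bounded together with two derivatives.

\medskip

In two dimensions we take data locally in the domain of the renormalized operator. Stationary random fields are typically unbounded, so we measure their size on balls of at least logarithmic radius. Let $\theta=\frac32$ if $d=1$ and $\theta=1$ if $d=2$, and set
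\[
\ell(x)=\log^\theta(e+|x|),\qquad[f]=\sup_{x\in\R^d}\ \sup_{N\ge\ell(x)}N^{-\frac d2}\|f\|_{L^2(B(x,N))}.
\]
The local form domain $\Hl$ of $H$ is defined in Section \ref{sec:form}.

\begin{theorem*}
Almost surely, for every $w$ as above and every $u_0\in\Hl$ with $[w*|u_0|^2]+[Hu_0]<\infty$, the renormalized equation \eqref{Hartree} on $\R^2$ has a unique global moderate solution with initial data $u_0$.
\end{theorem*}

There is no smallness assumption. Remark \ref{rem:data} associates such data to every bounded function, and gives stationary examples. In both theorems, the solution is the limit of a sequence of finite mass approximations. We do not treat the local cubic nonlinearity on $\R^2$, nor dimension three, and we do not claim that the class of initial data is preserved by the flow.

\medskip

Let us explain the proof. As in the work of Fritz and Dobrushin \cite{FD} on infinite particle systems, we want the energy in a ball of radius $N$ to remain of order $N^d$. The energy flux contains one more derivative than the energy, so this estimate does not close by itself. It would close if the frequencies were at most $N$. This suggests truncating the energy, as in the $I$-method \cite{CKSTT}, at a frequency equal to the radius of the ball. A Fourier multiplier has a large commutator with $\xi$, and we use instead the time average
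\[
v_h(t)=\frac1h\int_{t-h}^tu(s)\dd s,\qquad h=N^{-2}.
\]
This operation commutes with $H$ and is local in space. We estimate the local energy of $v_h$, and the linearized energy of $z_h(t)=v_h(t)-v_h(t-h)$. The second one gains a power of $N$, which allows us to recover $u$ by summation over the scales. By the commutator identity of Constantin, E and Titi \cite{CET}, both energies are conserved up to fluxes and to a remainder
\[
N^2\iint|\delta V|\,|\delta u|^2,
\]
where $\delta$ stands for time increments of length of order $h$. Sobolev inequalities are not enough to make this remainder smaller than the energy. For \eqref{Hartree}, the missing gain comes from the local conservation of mass. For \eqref{NLS}, it comes from local smoothing and Strichartz inequalities on time intervals of length $N^{-7/8}$, on which the noise is a perturbation after an exponential transform. Frequency dependent time intervals are used in this way in \cite{BGT,MZ1,MZ2}. What matters here is that $\frac78<1$. Finally, uniqueness follows by playing the logarithmic bound \eqref{mod1} against a polynomially small error, an idea due to Bourgain \cite{Bourgain}.

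\medskip

Section \ref{sec:form} defines the solutions and their approximations. The time averaged energies are studied in Section \ref{sec:energy} and the remainders are bounded in Section \ref{sec:rem}. Section \ref{sec:proof} concludes the proof of both theorems. These sections are deterministic, and the properties of the noise that they use are proved in Appendix \ref{app}.

\section{The local form and the notion of solution}\label{sec:form}

We write $\|\cdot\|$ for the norm of $L^2(\R^d)$. The letter $Q$ denotes a unit cube $j+[0,1)^d$ with $j\in\Z^d$.

\subsection{Factorization of the operator}

For $d=1$, write $\xi=W'$ with $W$ a Brownian motion. We set $\Hl=H^1_{\rm loc}$ and
\[
\langle Hf,g\rangle=\int f'\bar g'-W(f\bar g)'
\]
for $f,g\in\Hl$ with $g$ compactly supported.

For $d=2$, let $G$ be compactly supported, smooth away from $0$ and equal to $\frac1{2\pi}\log|x|$ near $0$. Set $X=G*\xi$. For a mollification $\xi_\sigma$ of the noise, let $X_\sigma=G*\xi_\sigma$ and $c_\sigma=\E|\nabla X_\sigma(0)|^2$. By \cite{HL}, for every $\kappa>0$,
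\begin{equation}\label{XY}
X_\sigma\to X\ \text{ in }C^{1-\kappa}_{\rm loc},\qquad\xi_\sigma+c_\sigma-\Delta X_\sigma-|\nabla X_\sigma|^2\to Y\ \text{ in }C^{-\kappa}_{\rm loc}
\end{equation}
in probability as $\sigma\to0$, for some stationary distribution $Y$. We use the renormalized operator in the divergence form of \cite{MZ2}, that is $\Hl=e^XH^1_{\rm loc}$ and
\begin{equation}\label{form2}
\langle H(e^Xf),e^Xg\rangle=\int e^{2X}\nabla f\cdot\nabla\bar g+\langle e^{2X}Y,f\bar g\rangle.
\end{equation}
On any ball, $e^{2X}Y=-\operatorname{div}b$ for a Hölder continuous field $b$, and the last term means $\int b\cdot\nabla(f\bar g)$.

The next proposition contains all that we need about the noise.

\begin{proposition}\label{prop:medium}
Almost surely, there exist a continuous function $\varphi>0$ with $\Hl=\varphi H^1_{\rm loc}$, a locally bounded function $P\ge0$ and a function $\Lambda\ge1$, constant on each cube $Q$, with the following properties. Set
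\[
A=H+\Lambda,\qquad Df=\varphi\nabla(f/\varphi),\qquad\D f=(Df,\sqrt Pf).
\]
\begin{enumerate}
\item[(i)] For $f,g\in\Hl$ with $g$ compactly supported, $\langle Af,g\rangle=\int\D f\cdot\overline{\D g}$ and $\|g\|\le\|\D g\|$.
\item[(ii)] We have $[\Lambda]<\infty$. In particular $\Lambda\le C\ell^{d/2}$.
\item[(iii)] If $d=1$, then $|\D f|$ is pointwise comparable to $|f'|+\sqrt\Lambda|f|$. Moreover, for every $N\ge1$ one can write $\xi=X_N''+Y_N$ with
\[
|X_N|\le C,\qquad N|X_N'|+|Y_N|\le CN^{\frac78}
\]
on every ball $B(x,6N)$ such that $N\ge\ell(x)$.
\end{enumerate}
\end{proposition}

We fix such a realization from now on. For a real Lipschitz function $\phi$, we have the Leibniz rule $D(\phi f)=\phi Df+f\nabla\phi$. If $\phi$ has compact support and $Af\in L^2_{\rm loc}$, testing against $\phi^2f$ gives the Caccioppoli inequality
\begin{equation}\label{cacc}
\|\phi\D f\|^2\le2\|\phi Af\|\,\|\phi f\|+4\|f\nabla\phi\|^2.
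\end{equation}

For a ball $B$, set $\|\mu\|_{\CQ(B)}^2=\sum_{Q\cap B\neq\emptyset}\|\mu\|_{L^1(Q)}^2$. Let $B'$ be the concentric ball whose radius is larger by a suitable constant depending on $w$. For $d=2$ and $\mu\ge0$, we have
\begin{equation}\label{stab}
\begin{gathered}
\int_B(w*\mu)^2+\int_B\mu\,(w*\mu)\le C\|\mu\|_{\CQ(B')}^2,\\
\|\mu\|_{\CQ(B)}^2\le C\min\Big(\int_{B'}(w*\mu)^2,\int_{B'}\mu\,(w*\mu)\Big).
\end{gathered}
\end{equation}
The first line holds because $w$ is bounded with compact support. For the second one, cut each $Q$ into cubes $q$ so small that $w*\mu\ge\frac12w(0)\int_q\mu$ on $q$. For $d=1$ the two integrals coincide, and the second line is the Cauchy--Schwarz inequality. In particular, a pointwise bound on $V$ controls the mass in unit cubes.

\begin{definition}\label{def:sol}
A solution with data $u_0$ is a function $u\in C(\R,L^2_{\rm loc})$ such that $V$ is locally bounded and, for every $t$, the function $U(t)=\int_0^tu(s)\dd s$ belongs to $\Hl$ and satisfies
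\[
i\big(u(t)-u_0\big)=HU(t)+\int_0^tV(s)u(s)\dd s
\]
when tested against compactly supported elements of $\Hl$.
\end{definition}

\begin{remark}\label{rem:data}
\normalfont Let $d=2$ and $g\in L^\infty$. Solve $Af=g$ in $\varphi H^1_0(B(0,k))$. For $\phi=e^{-|\cdot-y|/2}$, we have
\[
\|\phi f\|^2\le\|\D(\phi f)\|^2=\re\langle Af,\phi^2f\rangle+\|f\nabla\phi\|^2\le\|\phi g\|\,\|\phi f\|+\tfrac14\|\phi f\|^2.
\]
Letting $k\to\infty$ gives $u_0\in\Hl$ with $Au_0=g$ and $\sup_Q\|u_0\|_{L^2(Q)}<\infty$. The same inequality shows that it is unique. Since $Hu_0=g-\Lambda u_0$, it satisfies the assumptions of the second theorem. The function $\Lambda$ of Appendix \ref{app} is stationary under $\Z^2$, so $g=1$ gives a nonzero stationary field $u_0$.
\end{remark}

\subsection{Approximation by solutions of finite mass}

Let $u_0$ be as in one of the two theorems, and set
\[
\eps=\min\big(s-1,\tfrac1{64}\big)\ \text{ if }d=1,\qquad\eps=\tfrac34\ \text{ if }d=2.
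\]
Constants denoted by $C$ may depend on the noise, on $w$ and on $u_0$. Take a smooth function $0\le\chi\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Let $\chi_n=\chi(\cdot/n)$ and $\Lambda_n=\Lambda\one_{B(0,2n)}$, and consider
\begin{equation}\label{approx}
i\partial_tu^n=(A-\Lambda_n)u^n+V^nu^n,\qquad V^n=w*|u^n|^2,\qquad u^n(0)=\chi_nu_0.
\end{equation}
The form of $A-\Lambda_n$ is closed and bounded from below on $\mathcal H^1=\{f\in\Hl\cap L^2:\D f\in L^2\}$. The nonlinearity is Lipschitz on bounded subsets of $\mathcal H^1$, by (iii) and the Sobolev embedding if $d=1$, and by the Leibniz rule if $d=2$. The usual fixed point argument and the conservation of mass and energy thus give a global solution $u^n\in C(\R,\mathcal H^1)$, see \cite[Section 3.3]{Caz}. We set
\[
\g=H(\chi_nu_0)+V^n(0)\chi_nu_0,
\]
which is the right hand side of \eqref{approx} at $t=0$.

\begin{lemma}\label{lem:data}
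Uniformly in $n$, we have $[\D u^n(0)]+[V^n(0)]\le C$. If $N\ge\ell(x)$ and $f\in\Hl$ is supported in $B(x,6N)$, then
\[
|\langle\g,f\rangle|\le CN^{\frac d2}\Big(\frac{\ell(|x|+N)}N\Big)^\eps\big(\|\D f\|+N\|f\|\big).
\]
\end{lemma}

\begin{proof}
We first check that $[u_0]+[\D u_0]<\infty$ and
\begin{equation}\label{Hu0}
|\langle Hu_0,f\rangle|\le CN^{\frac d2-\eps}\big(\|\D f\|+N\|f\|\big).
\end{equation}
For $d=2$, \eqref{Hu0} is immediate, and $[\sqrt\Lambda u_0]<\infty$ by (ii) and \eqref{stab}. Testing $Au_0=Hu_0+\Lambda u_0$ against $\phi^2u_0$, with $\phi$ a cutoff, then gives $[\D u_0]<\infty$.

For $d=1$, we have $[\D u_0]<\infty$ by (ii) and (iii), and
\[
\langle Hu_0,f\rangle=\int u_0'\bar f'-X_N'(u_0\bar f)'+Y_Nu_0\bar f.
\]
The last two terms are bounded with (iii). For the first one, mollify $u_0'$ at scale $1/N$. On $B(x,6N)$, the error has $L^2$ norm at most $CN^{\frac12-\eps}$, and the derivative of the mollified function has $L^2$ norm at most $CN^{\frac32-\eps}$. An integration by parts gives \eqref{Hu0}.

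The bounds on $\D u^n(0)$ and $V^n(0)$ follow. Next,
\[
\langle H(\chi_nu_0),f\rangle=\langle Hu_0,\chi_nf\rangle+\int\nabla\chi_n\cdot\big(u_0\overline{Df}-\bar fDu_0\big).
\]
The norm of $|\nabla\chi_n|(|u_0|+|Du_0|)$ in $L^2(B(x,6N))$ is at most $Cn^{-1}\min(n,N)^{d/2}\le C$. Hence \eqref{Hu0} also holds for $\chi_nu_0$. Finally $V^n(0)\le C\ell$ and $\int_{B(x,6N)}V^n(0)|u_0|^2\le CN^d$, by \eqref{stab} if $d=2$ and because $u_0$ is bounded if $d=1$. The nonlinear term thus contributes at most $C\ell(|x|+N)^{1/2}N^{d/2}\|f\|$. This is enough because $1\le\ell(|x|+N)\le CN$.
\end{proof}

\section{Time averaged energies}\label{sec:energy}

In this section and the next one, we drop the index $n$ from $u^n$ and $V^n$, and all the constants are independent of $n$. We only use the solution for positive times, and we redefine $u(t)=u(0)$ for $t<0$.

\subsection{The a priori bound}

For $h>0$, set
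\[
S_hf(t)=f(t-h),\qquad\delta_h=1-S_h,\qquad I_hf(t)=\frac1h\int_{t-h}^tf(s)\dd s,\qquad K_h=\delta_hI_h.
\]
These operators satisfy
\begin{equation}\label{alg}
\partial_tI_h=h^{-1}\delta_h,\qquad I_{2h}=\tfrac12(1+S_h)I_h=I_h-\tfrac12K_h,\qquad K_{2h}=\tfrac12(1+S_h)^2K_h.
\end{equation}
The functions $v_h=I_hu$ and $z_h=K_hu$ belong to $C^1(\R,\mathcal H^1)$. For $t\le0$ they are equal to $u(0)$ and to $0$ respectively. For $\Gamma\in\{I_h,K_h\}$ we have
\begin{equation}\label{eqG}
i\partial_t\Gamma u=A\Gamma u+\Gamma\big((V-\Lambda_n)u\big)-\gamma\g,\qquad\gamma=\Gamma\one_{t<0}.
\end{equation}
On $[0,\infty)$, we have $|\gamma|\le1$ and the total variation of $\gamma$ is at most $2$. It vanishes after time $h$ if $\Gamma=I_h$, and after time $2h$ if $\Gamma=K_h$.

Let $L$ be a large parameter and
\[
R(x)=L\log^\theta(L^2+|x|)\ge\ell(x).
\]
For $L$ large, $R$ is $10^{-3}$-Lipschitz and $R(\lambda x)\le(1+\log\lambda)^\theta R(x)$ for $\lambda\ge1$. A pair $(x,N)$ is \emph{admissible} if $N\ge R(x)$. To such a pair we always associate
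\[
h=N^{-2},\qquad B_a=B(x,aN),\qquad r=R(|x|+N),\qquad\omega=(r/N)^\eps.
\]
We have $L\le r\le2N$, $R\le Cr$ on $B_{100}$, and
\begin{equation}\label{slow}
r(y,N')\le C(1+\log\lambda)^\theta\,r(x,N)\qquad\text{if }y\in B_{100},\ N'\le\lambda N,\ \lambda\ge1.
\end{equation}
Given $t\ge0$, we write $|f|_a=\sup_{s\le t}\|f(s)\|_{L^2(B_a)}$. With suprema taken over all admissible pairs, we define
\begin{align*}
M_1(t)&=1+\sup N^{-d}\big(|\D v_h|_1^2+|I_hV|_1^2+\omega^{-2}|\D z_h|_1^2\big),\\
M_2(t)&=\sup N^{2-d}\omega^{-2}|z_h|_1^2,
\end{align*}
and $M=M_1+M_2$.

For fixed $n$, the quantities $\|\D v_h\|$, $\|I_hV\|$ and $\|\D z_h\|$ are bounded on bounded time intervals, uniformly in $N$. So is $N\|z_h\|$, because $u$ is bounded in $\mathcal H^1$ and Lipschitz in its dual. Since $N^d\omega^2\ge N^{d-2\eps}\to\infty$, the function $M$ is finite and continuous. Lemma \ref{lem:data} gives $M(0)\le C$.

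\begin{proposition}\label{prop:apriori}
There exists $C_0$ such that, for every $T\ge1$ and every $L$ large enough depending on $T$, we have $M(T)\le C_0e^{C_0T}$ for all $n$.
\end{proposition}

The proof is a continuity argument, which is completed at the end of Section \ref{sec:rem}. Until then we fix $T$ and $M_*$, and we assume that
\[
0\le t\le T,\qquad M(t)\le M_*.
\]
Constants $C_*$ may depend on $T$ and $M_*$, while constants $C$ do not. Neither depends on $L$ or on the admissible pair. An \emph{increment} of $f$ is a function $\delta f(s)=f(s-a)-f(s-b)$ with $a,b\in[0,2h]$. The parameters $a,b$ may differ at each occurrence of $\delta$.

\begin{lemma}\label{lem:cons}
For every admissible pair,
\begin{gather}
|\D v_h|_{100}+|I_hV|_{100}+\omega^{-1}|\D z_h|_{100}\le C\sqrt{M_1}\,N^{\frac d2},\label{c1}\\
|z_h|_{100}+|u-v_h|_{100}+|\delta u|_{100}\le C\sqrt M\,N^{\frac d2-1}\omega,\label{c2}\\
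|V|_{50}\le C_*N^{\frac d2},\qquad|(V-\Lambda_n)u|_{10}\le C_*r^{\frac12}N^{\frac d2}.\label{c3}
\end{gather}
For $s\le t$ and $y\in\R^d$, we have
\begin{equation}\label{c4}
V(s,y)\le C_*R(y)^{1/\theta}.
\end{equation}
If $d=1$, then $z_h$ and $u-v_h$ are bounded by $C_*$ on $(-\infty,t]\times B_{100}$.
\end{lemma}

\begin{proof}
For $y\in B_{100}$, the pair $(y,\sqrt2N)$ is admissible. By \eqref{alg}, $I_h$ and $K_h$ are combinations of delays of $I_{h/2}$ and $K_{h/2}$. A covering argument and \eqref{slow} give \eqref{c1} and the bound on $z_h$ in \eqref{c2}.

Let $h_k=2^{-k}h$ and $N_k=2^{k/2}N$. By \eqref{alg},
\begin{equation}\label{dyadic}
u-v_h=\frac12\sum_{k\ge1}z_{h_k},\qquad h\,\partial_tv_h=z_h+\delta_h(u-v_h).
\end{equation}
Hence every increment has the form
\begin{equation}\label{incr}
\delta u(s)=\sum_{k\ge0}\int z_{h_k}(s-b)\,\mu_k(\mathrm db),
\end{equation}
where the $\mu_k$ are measures on $[0,\infty)$ of total variation at most $C$. Since $d\le2$ and $\sum_k\omega(x,N_k)\le C\omega$ by \eqref{slow}, we obtain \eqref{c2}.

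Let $d=1$. By (iii) and the Gagliardo--Nirenberg inequality, $|z_{h_k}|\le C_*\omega(x,N_k)$ on $B_{100}$, which gives the last assertion. Since $|v_h|^2\le I_hV$, we get $\int_{B_{100}}(|v_h|^4+|u|^4)\le C_*N$. Moreover
\[
\sup_{B_1}|v_h|^3\le\frac1{2N}\int_{B_1}|v_h|^3+3\int_{B_1}|v_h|^2|v_h'|\le C_*N.
\]
For the pair $(y,R(y))$, this gives \eqref{c4}.

Let $d=2$. We have $\rho(s)\le2I_h\rho(s)+\frac2h\int_0^h|u(s)-u(s-a)|^2\dd a$. By \eqref{c2}, the last term has integral at most $C_*$ on $B_{100}$. Thus $|V|_{50}\le C_*N$. For the pair $(y,R(y))$, this and \eqref{stab} bound the mass of the cubes near $y$ by $C_*R(y)$, which gives \eqref{c4}.

In both dimensions, $V+\Lambda\le C_*r$ on $B_{10}$, and $\int_{B_{10}}(V+\Lambda)\rho\le C_*N^d$ by (ii) and \eqref{stab}. This proves the second bound in \eqref{c3}.
\end{proof}

We fix two smooth cutoffs with values in $[0,1]$, whose derivatives of order $k$ are $O(N^{-k})$. The function $\phi$ is equal to $1$ on $B_2$ and supported in $B_3$. The function $\psi$ is equal to $1$ on $B_4$ and supported in $B_6$.

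Let $y=\Gamma u(s)-\Gamma u(s')$ with $s,s'\le t$. Integrate \eqref{eqG} over the positive times between $s'$ and $s$, and test against $\psi^2y$. With \eqref{c3} and Lemma \ref{lem:data}, we get
\begin{equation}\label{pair}
\begin{aligned}
\|\psi y\|^2\le{}&C|s-s'|\,|\D\Gamma u|_6\big(|\D\Gamma u|_6+N^{-1}\|\psi y\|\big)+C_*|s-s'|\,r^{\frac12}N^{\frac d2}\|\psi y\|\\
&+ChN^{\frac d2}\omega\big(|\D\Gamma u|_6+N\|\psi y\|\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:M2}
If $L$ is large enough depending on $T$ and $M_*$, then $M_2(t)\le CM_1(t)$.
\end{lemma}

\begin{proof}
We have $r^{1/2}\le2L^{-1/2}N\omega$, so $C_*r^{1/2}\le N\omega$ for large $L$. Applying \eqref{pair} with $s'=s-h$ to both choices of $\Gamma$ gives
\begin{equation}\label{second}
|z_h|_1\le C\sqrt{M_1}\,N^{\frac d2-1},\qquad|\delta_hz_h|_1\le C\sqrt{M_1}\,N^{\frac d2-1}\omega.
\end{equation}
The first bound is enough if $N\le2r$. Otherwise we argue as for Marchaud's inequality. The last identity in \eqref{alg} gives $z_h=\frac12z_{2h}+\frac14(3+S_h)\delta_hz_h$. By iteration,
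\[
|z_h|_1\le2^{-m}|z_{2^mh}|_1+\sum_{k=0}^{m-1}2^{-k}|\delta_{2^kh}z_{2^kh}|_1,
\]
where all the norms are taken on $B(x,N)$. Let $m$ be the largest integer with $2^{-m/2}N\ge r$. For $k\le m$, cover $B(x,N)$ by $C2^{kd/2}$ balls of radius $2^{-k/2}N$ centered in $B(x,N)$. The corresponding pairs are admissible. By \eqref{second} and \eqref{slow}, the term of index $k$ is at most
\[
C\,2^{-k}\,2^{k(1+\eps)/2}\sqrt{M_1}\,N^{\frac d2-1}\omega.
\]
The first term satisfies the same bound with $k=m$, because $2^{m\eps/2}\omega\ge\frac12$. The sum is bounded uniformly in $m$ since $\eps<1$.
\end{proof}

\subsection{The energy inequality}

For an admissible pair, define
\[
\CR=N^2\sup\int_0^t\int_{B_3}|\delta V|\,|\delta u|\,|\delta u|,
\]
where the supremum is over the three increments. For $d=2$, set $\|\Psi\|_\star^2=\sum_Q\|\Psi\|_{W^{1,\infty}(Q)}^2$ and
\[
\CR'=\sup\Big|\int\Psi\,\delta\rho(s)\Big|.
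\]
This supremum is over increments, times $s\le t$ and real Lipschitz functions $\Psi$ supported in $B_4$ with $\|\Psi\|_\star\le1$. For $d=1$, set $\CR'=0$.

\begin{lemma}\label{lem:energy}
With a supremum over admissible pairs,
\[
M_1(t)\le C\sqrt{M(t)}+C\int_0^tM(s)\dd s+C_*\sup\Big(\frac1N+\frac{\CR}{N^d\omega^2}+\frac{\CR'}\omega\Big).
\]
\end{lemma}

\begin{proof}
We omit the index $h$. We call \emph{remainder} any superposition of terms $\int\phi^2\,\delta V\,\delta u\,\overline{\delta u}$ with respect to a measure of total variation at most $CN^2$ on the parameters of the increments. The time integral of a remainder is at most $C\CR$. Note that $z$, $h\partial_tv$ and $h\partial_tz$ are superpositions of increments of $u$ with bounded total variation, and that the same holds for $V$.

Test \eqref{eqG} against $2\phi^2\partial_t\Gamma u$ and take the real part. The left hand side vanishes and we obtain
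\begin{equation}\label{id}
\begin{aligned}
&\frac{\mathrm d}{\mathrm dt}\int\phi^2\big(|\D\Gamma u|^2-\Lambda_n|\Gamma u|^2\big)+2\re\int\phi^2\,\Gamma(Vu)\,\partial_t\overline{\Gamma u}\\
&\qquad=-4\re\int\phi\nabla\phi\cdot D\Gamma u\;\partial_t\overline{\Gamma u}+2\gamma\re\langle\g,\phi^2\partial_t\Gamma u\rangle.
\end{aligned}
\end{equation}

\smallskip
\noindent\textbf{The nonlinear term.} At a given time $s$, set $\tilde u=u-v(s)$ and $\tilde V=V-IV(s)$. On $[s-2h,s]$, their values are averages of increments. At time $s$ we have
\begin{gather*}
I(Vu)=(IV)v+I(\tilde V\tilde u),\qquad I\rho=|v|^2+I|\tilde u|^2,\\
K(Vu)=(IV)z+(KV)v+K(\tilde V\tilde u),\qquad\partial_tK\rho=2\re(v\,\partial_t\bar z)+h^{-1}\delta_h^2|\tilde u|^2.
\end{gather*}
The integrals $\int\phi^2(\partial_tIV)(I\rho-|v|^2)$ and $\int\phi^2(\partial_tIV)|z|^2$ are remainders. Up to remainders, the nonlinear term in \eqref{id} is therefore equal to
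\begin{align*}
&\int\phi^2(IV)\,\partial_tI\rho-\frac{\mathrm d}{\mathrm dt}\int\phi^2(IV)(I\rho-|v|^2)&&\text{if }\Gamma=I,\\
&\int\phi^2(KV)\,\partial_tK\rho+\frac{\mathrm d}{\mathrm dt}\int\phi^2(IV)|z|^2&&\text{if }\Gamma=K.
\end{align*}
Since $w$ is even,
\[
\int\phi^2(\Gamma V)\,\partial_t\Gamma\rho=\frac12\frac{\mathrm d}{\mathrm dt}\int\phi^2(\Gamma V)(\Gamma\rho)+\frac12\int\Psi_\Gamma\,\partial_t\Gamma\rho,
\]
where
\[
\Psi_\Gamma(y)=\int w(y-y')\big(\phi(y)^2-\phi(y')^2\big)\Gamma\rho(y')\dd y'.
\]
This function vanishes if $d=1$. We have thus computed the time derivatives of
\begin{align*}
\mathcal E_I&=\int\phi^2\Big(|\D v|^2+\tfrac12(IV)(I\rho)-\Lambda_n|v|^2-(IV)(I\rho-|v|^2)\Big),\\
\mathcal E_K&=\int\phi^2\Big(|\D z|^2+\tfrac12(KV)(K\rho)+(IV-\Lambda_n)|z|^2\Big).
\end{align*}
Each of them is the sum of the right hand side of \eqref{id}, of $-\frac12\int\Psi_\Gamma\partial_t\Gamma\rho$ and of a remainder. We set $\omega_I=1$ and $\omega_K=\omega$.

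\smallskip
\noindent\textbf{The fluxes.} By \eqref{c1} and \eqref{c2}, the first term on the right of \eqref{id} is bounded at time $s$ by
\[
CN^{-1}\cdot\sqrt{M(s)}\,N^{\frac d2}\omega_\Gamma\cdot N^2\sqrt{M(s)}\,N^{\frac d2-1}\omega\le CM(s)N^d\omega_\Gamma^2.
\]
For $d=2$, we have $\|\Psi_\Gamma\|_\star\le CN^{-1}\|\Gamma\rho\|_{\CQ(B_5)}$. Here $\|I\rho\|_{\CQ(B_5)}\le C_*N$. Since the mass of each cube is at most $C_*r$, the Cauchy--Schwarz inequality and \eqref{c2} give
\begin{equation}\label{Krho}
\|K\rho\|_{\CQ(B_5)}\le C_*r^{\frac12}\omega.
\end{equation}
Hence $\|\Psi_\Gamma\|_\star\le C_*\omega_\Gamma$ and $|\int\Psi_\Gamma\partial_t\Gamma\rho|\le C_*N^2\omega_\Gamma\CR'$.

\smallskip
\noindent\textbf{The initial layer.} On $[0,h]$ we have $v-u(0)=z$. So the last term of \eqref{id} equals $2\gamma\re\langle\g,\phi^2\partial_tz\rangle$ for both choices of $\Gamma$. We integrate by parts in time and use Lemma \ref{lem:data}. The time integral of this term is at most
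\[
CN^{\frac d2}\omega\big(|\D z|_3+N|z|_3\big)\le C\sqrt{M(t)}\,N^d\omega^2.
\]

\smallskip
\noindent\textbf{Coercivity.} We have $\mathcal E_I(0)\le CN^d$ and $\mathcal E_K(0)=0$. By (ii), \eqref{stab} and \eqref{c1},
\[
\int\phi^2\Lambda_n|v|^2\le\int_{B_3}\Lambda\,I\rho\le C\sqrt{M(t)}\,N^d.
\]
The last term of $\mathcal E_I$ and the last two terms of $\mathcal E_K$ are bounded by
\[
C_*\,r\,\sup|\delta u|_{100}^2\le C_*N^{d-1}\omega^2.
\]
For the term $(KV)(K\rho)$, this follows from \eqref{c4} if $d=1$, and from the argument for \eqref{Krho} if $d=2$. Finally, $\int_{B_1}(IV)^2\le C\int\phi^2(IV)(I\rho)$ by \eqref{stab}. We integrate in time, divide by $N^d\omega_\Gamma^2$ and take the supremum to conclude.
\end{proof}

\section{Bounds on the remainders}\label{sec:rem}

\subsection{Cubic nonlinearity in one dimension}

We need the following form of the local smoothing inequality of \cite{KPV}. Set $\mathcal L=i\partial_t+\partial_x^2$ and $\|f\|_-=\|(N-\partial_x^2)^{-1/2}f\|$.

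\begin{lemma}\label{lem:smoothing}
For $a\ge N^{3/2}$ and $Z\in L^2(\R^2)$, we have
\[
\|Z\|_{L^\infty_xL^2_t}^2\le C\int_\R\Big(a\|Z(t)\|_-^2+a^{-1}\|\mathcal LZ(t)\|^2\Big)\dd t.
\]
\end{lemma}

\begin{proof}
By the Plancherel theorem in time and the Cauchy--Schwarz inequality in the spatial frequency $p$, it suffices to bound
\[
\int_\R\frac{\mathrm dp}{a(N+p^2)^{-1}+a^{-1}(p^2-\lambda)^2}
\]
uniformly in $\lambda\in\R$. The region $p^2\le N$ contributes at most $4N^{3/2}/a$. Elsewhere the integrand is at most $2ap^2/(a^2+p^2(p^2-\lambda)^2)$. Where $p^2\ge\lambda/2$, we use the variable $p^3-\lambda p$, whose derivative is at least $p^2$. Where $p^2<\lambda/2$, we have $|p^2-\lambda|\ge p^2$ and we use the variable $p^3$.
\end{proof}

\begin{proposition}\label{prop:1d}
If $d=1$, then $\CR\le C_*N^{1-\frac1{32}}$.
\end{proposition}

\begin{proof}
We prove that, for every admissible pair and all $a,b\ge0$,
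\begin{equation}\label{cubic}
\int_0^t\int_{B_3}|u(s-a)|\,|z_h(s-b)|^3\dd x\dd s\le C_*N^{-1-\frac1{32}}.
\end{equation}
This implies the proposition. Indeed, we have $|\delta V|\le(|u(s-a)|+|u(s-a')|)|\delta u|$ for some $a,a'\in[0,2h]$. We use the Hölder inequality with the weight $|u(s-a)|$, then \eqref{incr} and the Minkowski inequality. By \eqref{cubic} for the pairs $(x,N_k)$, the resulting series is geometric.

Write $z=z_h$ and $U(s)=u(s+b-a)$. We have to integrate $|U||z|^3$ over $[0,t-b]\times B_3$. By Lemma \ref{lem:cons}, we have $|u|\le C_*N^{1/3}$ and $|z|\le C_*$ on $B_6$, as well as
\[
|z|_6+|\delta u|_6\le C_*N^{-\frac12},\qquad|z'|_6+|\D v_h|_6\le C_*N^{\frac12}.
\]
The times $s\le2h$ thus contribute at most $C_*N^{-8/3}$. We cut the remaining times into at most $2T/\tau$ intervals $J$ of length at most $\tau=N^{-7/8}$. Since $\tau N^{-1-\frac1{32}}=N^{-\frac{61}{32}}$, it suffices to prove
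\begin{equation}\label{goal}
\int_J\int_{B_3}|U||z|^3\le C_*N^{-\frac{61}{32}}.
\end{equation}

\smallskip
\noindent\textbf{Removing the noise.} On $J$, equation \eqref{eqG} reads $i\partial_tz=Hz+F$ with $F=K_h((V+\Lambda-\Lambda_n)u)$. We have $|\delta(Vu)|\le C_*N^{2/3}|\delta u|$ and $\Lambda\le CN^{1/2}$ on $B_6$, so $|F|_6\le C_*N^{1/6}$. With the notation of (iii), the function $y=e^{-X_N}z$ satisfies
\[
\mathcal Ly=-2X_N'y'+\big(Y_N-(X_N')^2\big)y+e^{-X_N}F.
\]
This is checked by testing the equation for $z$ against $e^{-X_N}f$ with $f\in C_c^\infty$. For $\zeta=\psi y$, we get on $J$
\begin{equation}\label{zeta}
\|\zeta\|\le C_*N^{-\frac12},\qquad\|\mathcal L\zeta\|\le C_*N^{\frac38}=C_*\tau^{-1}N^{-\frac12},\qquad\|\zeta\|_-\le C_*N^{-\frac32}.
\end{equation}
For the last bound, we write $z(s)=\int_{s-h}^s\partial_tv_h$ and use \eqref{eqG}, \eqref{c3} and (iii). This gives
\[
|\langle\zeta,f\rangle|\le C_*h\big(N^{\frac12}\|\D(\psi e^{-X_N}f)\|+N\|f\|\big)\le C_*N^{-\frac32}\big(\|f'\|+N^{\frac12}\|f\|\big).
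\]

The Strichartz inequality for the free equation \cite[Theorem 2.3.3]{Caz} bounds the norm of $\zeta$ in $L^8(J,L^4)$ by $C\|\zeta\|_{L^\infty(J,L^2)}+C\|\mathcal L\zeta\|_{L^1(J,L^2)}\le C_*N^{-1/2}$. By the Hölder inequality in time,
\begin{equation}\label{str}
\|\zeta\|_{L^4(J\times\R)}^2\le C_*\tau^{\frac14}N^{-1},\qquad\|\zeta\|_{L^3(J,L^4)}^3\le C_*\tau^{\frac58}N^{-\frac32}.
\end{equation}
Extend $\zeta$ outside $J$ by the free flow. Multiply it by a time cutoff equal to $1$ on $J$, with support of length at most $3\tau$ and derivative $O(\tau^{-1})$. Lemma \ref{lem:smoothing} with parameter $N^{15/8}$ and \eqref{zeta} give
\begin{equation}\label{ls}
\|\zeta\|_{L^\infty_xL^2(J)}^2\le C_*\tau N^{-\frac98}=C_*N^{-2}.
\end{equation}

\smallskip
\noindent\textbf{Freezing the weight.} Let $|s-s'|\le1/N$. By \eqref{pair}, the function $\psi(v_h(s)-v_h(s'))$ has $L^2$ norm at most $C_*$. Its derivative has $L^2$ norm at most $C_*N^{1/2}$, so its $L^4$ norm is at most $C_*N^{1/8}$. The function $u-v_h$ is bounded by $C_*$ in $L^2(B_6)\cap L^\infty(B_6)$. Therefore
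\[
\|U(s)-U(s')\|_{L^4(B_3)}\le C_*N^{\frac18}.
\]
Choose at most $CN^{1/8}$ times $s_j\in J$ such that every point of $J$ is within $1/N$ of one of them. Let $U_*=\max_j|U(s_j)|$. By \eqref{c3}, $\|U_*\|_{L^4(B_3)}^4\le C_*N^{9/8}$. With \eqref{ls}, we obtain
\[
\|U_*\zeta\|_{L^2(J\times B_3)}^2\le\|U_*\|_{L^4(B_3)}^2\|\zeta\|_{L^\infty_xL^2(J)}\|\zeta\|_{L^2(J\times\R)}\le C_*N^{\frac9{16}}N^{-1}\tau^{\frac12}N^{-\frac12}=C_*N^{-\frac{11}8}.
\]
Since $|z|\le C|\zeta|$ on $B_3$, the bounds \eqref{str} give
\begin{align*}
\int_J\int_{B_3}|U||z|^3&\le C\|U_*\zeta\|_{L^2(J\times B_3)}\|\zeta\|_{L^4(J\times\R)}^2+C_*N^{\frac18}\|\zeta\|_{L^3(J,L^4)}^3\\
&\le C_*N^{-\frac{61}{32}}+C_*N^{-\frac{123}{64}}.
\end{align*}
This proves \eqref{goal}.
\end{proof}

\subsection{Hartree nonlinearity in two dimensions}

No dispersive estimate is needed in this case.

\begin{proposition}\label{prop:2d}
If $d=2$, then $\CR'\le C_*N^{-\frac16}\omega$ and $\CR\le C_*N^{2-\frac16}\omega^2$.
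\end{proposition}

\begin{proof}
We apply the conservation of mass to a much finer average. Choose $k$ with $N^2\le N_k\le2N^2$, and set $\hat h=h_k$, $\hat v=v_{\hat h}$ and $\hat\omega=\omega(x,N_k)$. Since $\eps=\frac34$, \eqref{slow} gives $\hat\omega\le CN^{-2/3}\omega$. By \eqref{c2} for the pair $(x,N_k)$, the function $u-\hat v$ and the increments of $u$ over times at most $\hat h$ are bounded by $C_*\hat\omega$ in $L^2(B_4)$. The sequence $N_j\omega(x,N_j)$ increases at least geometrically. Thus \eqref{alg} and \eqref{c1} give
\[
h|D\hat v|_4\le C_*h(N+N_k\hat\omega)\le C_*(N^{-1}+\hat\omega).
\]

Let $\Psi$ be as in the definition of $\CR'$. The mass of $u$, and hence of $\hat v$, in each cube meeting $B_4$ is at most $C_*r$. Therefore
\[
\|\Psi u\|+\|\Psi\hat v\|+\|\hat v\nabla\Psi\|\le C_*r^{\frac12}.
\]
Consider $\int\Psi(\rho(s)-\rho(s'))$ with $s'\le s\le t$ and $s-s'\le2h$. If $s\le\hat h$, it is bounded by $C_*r^{1/2}\hat\omega$, because $u$ is constant for negative times. Otherwise, up to an error of that size, we may replace $s'$ by $\max(s',\hat h)$ and then $\rho$ by $|\hat v|^2$. For $\sigma\ge\hat h$, equation \eqref{eqG} gives
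\[
\frac{\mathrm d}{\mathrm d\sigma}\int\Psi|\hat v|^2=2\operatorname{Im}\int\overline{\hat v}\,\nabla\Psi\cdot D\hat v+2\operatorname{Im}\int\Psi\,\overline{\hat v}\;I_{\hat h}\big(V(u-\hat v(\sigma))\big),
\]
where we used that $(I_{\hat h}V)|\hat v|^2$ is real. The right hand side is bounded by $C_*r^{1/2}(|D\hat v|_4+r\hat\omega)$. Since $rh\le1$, we conclude that
\[
\CR'\le C_*r^{\frac12}(N^{-1}+\hat\omega)\le C_*N^{-\frac16}\omega.
\]
In the last step we used $r\le2N$ and $r^{1/2}N^{-1}=(rN)^{-1/4}\omega$.

Taking $\Psi$ proportional to $w(y-\cdot)$ shows that $|\delta V|\le C_*N^{-1/6}$ on $B_3$. The bound on $\CR$ now follows from \eqref{c2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
We have $N\ge L$ and $\omega\ge(L/N)^\eps$, with $2\eps\le\frac1{32}$ if $d=1$. By Propositions \ref{prop:1d} and \ref{prop:2d}, the last term in Lemma \ref{lem:energy} is at most $C_*L^{-2\eps}$ if $d=1$ and $C_*L^{-1/6}$ if $d=2$. For $L$ large depending on $T$ and $M_*$, it is at most $1$ and Lemma \ref{lem:M2} applies. After absorbing the square root, we get
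\[
M(t)\le C_0\Big(1+\int_0^tM(s)\dd s\Big)
\]
as long as $t\le T$ and $M(t)\le M_*$. The constant $C_0\ge M(0)$ does not depend on $T$, $M_*$, $L$ or $n$. We take $M_*=2C_0e^{C_0T}$, and conclude by the Gronwall lemma and the continuity of $M$.
\end{proof}

\section{Existence and uniqueness}\label{sec:proof}

Complex conjugation reverses time and preserves the assumptions on the data, so we only consider positive times. The two theorems follow from Propositions \ref{prop:ex} and \ref{prop:un}.

\subsection{Existence}

\begin{proposition}\label{prop:ex}
The sequence $(u^n)$ is relatively compact in $C([0,T],L^2_{\rm loc})$ for every $T$, and its limit points are moderate solutions with data $u_0$.
\end{proposition}

\begin{proof}
Fix $T$, and $L$ as in Proposition \ref{prop:apriori}. By \eqref{c4}, the functions $u^n$ satisfy \eqref{mod1} uniformly in $n$. Lemma \ref{lem:cons} at $x=0$ gives, for $N\ge R(0)$ and times in $[0,T]$,
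\[
\|\D v_h^n\|_{L^2(B(0,N))}\le C_TN^{\frac d2},\qquad\|u^n-v_h^n\|_{L^2(B(0,N))}+\|\delta u^n\|_{L^2(B(0,N))}\le C_TN^{-\frac\eps2}.
\]
In particular \eqref{mod2} holds uniformly in $n$, the case $N\le R(0)$ being a consequence of \eqref{mod1}.

Fix a ball $B$. For each large $N$, the sequence $v_h^n/\varphi$ is bounded in $H^1(B)$ and uniformly Lipschitz in time with values in $L^2(B)$. By the Rellich and Ascoli theorems, $(v_h^n)_n$ is relatively compact in $C([0,T],L^2(B))$. It approximates $(u^n)_n$ uniformly as $N\to\infty$, which proves compactness.

Along a convergent subsequence, $V^nu^n\to Vu$ in $C([0,T],L^2_{\rm loc})$. For $d=1$ this uses the uniform bound \eqref{mod1}. The function $U^n(t)=\int_0^tu^n$ satisfies
\[
AU^n(t)=i\big(u^n(t)-\chi_nu_0\big)-\int_0^t(V^n-\Lambda_n)u^n.
\]
By \eqref{cacc}, $\D U^n(t)$ is bounded in $L^2_{\rm loc}$. We pass to the limit and obtain Definition \ref{def:sol}. The bounds \eqref{mod1} and \eqref{mod2} are preserved in the limit, and a diagonal argument gives a global solution.
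\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{prop:un}
Two moderate solutions with the same initial data coincide.
\end{proposition}

\begin{proof}
Let $u_1,u_2$ satisfy \eqref{mod1} and \eqref{mod2} on $[0,T]$ with the same $\kappa\le1$, and suppose that $u_1(t_0)=u_2(t_0)$. The constants below depend on these bounds and on $T$, but not on $t_0$ or $N$. Set
\[
y=u_1-u_2,\qquad F=V_1u_1-V_2u_2-\Lambda y
\]
on $[t_0,T]$, and extend both functions by $0$ before $t_0$. For $N$ large, let
\[
\phi=e^{-|x|/N},\qquad h=N^{-2},\qquad v=I_hy,\qquad m(t)=N^{-1}+\sup_{s\le t}\|\phi y(s)\|.
\]
The local $L^2$ norms of $y$ and $F$ grow at most polynomially. The region $|x|\ge N\log^2N$ therefore contributes $O(N^{-1})$ to their weighted norms. In the complementary region, $V_1$, $V_2$, $\Lambda$ and the masses in unit cubes are at most $C\log N$. For $d=2$, we also have $|V_1-V_2|(x)\le C(\log N)^{1/2}\|y\|_{L^2(B(x,C))}$ there. In both dimensions we get
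\[
\|\phi F(t)\|\le Cm(t)\log N.
\]
We apply \eqref{mod2} with radius $N\log^2N$ on $O(\log^4N)$ consecutive time intervals to get
\[
\|\phi(y-v)(t)\|\le CN^{-\frac\kappa2}.
\]

Definition \ref{def:sol} gives $v\in C^1(L^2_{\rm loc})$, $v(t)\in\Hl$ and $i\partial_tv=Av+I_hF$. By \eqref{cacc}, the local norms of $\D v$ grow at most polynomially, so we may test this equation against $\phi^2v$. Since $\|\phi\partial_tv\|\le2N^2m$, inequality \eqref{cacc} gives $\|\phi\D v\|\le CNm$. Taking the imaginary part, we find
\[
\frac{\mathrm d}{\mathrm dt}\|\phi v\|^2\le\Big(\frac4N\|\phi Dv\|+2\|\phi I_hF\|\Big)\|\phi v\|\le Cm\,\|\phi v\|\log N.
\]
Hence
\[
m(t)\le CN^{-\frac\kappa2}+C_1\log N\int_{t_0}^tm(s)\dd s,
\]
and $m(t)\le CN^{-\frac\kappa2+C_1(t-t_0)}$ by the Gronwall lemma. Letting $N\to\infty$ shows that $y=0$ for $t-t_0\le\kappa/(4C_1)$. Finitely many such steps cover $[0,T]$.
\end{proof}

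\begin{remark}
\normalfont By uniqueness, the whole sequence $(u^n)$ converges, and its limit does not depend on $\chi$, $\varphi$ or $\Lambda$. The class of moderate solutions is invariant under translations. Hence, if $(\xi,u_0)$ is stationary under $\Z^d$ or $\R^d$, so is $u$.
\end{remark}

\appendix
\section{Stochastic bounds and construction of the factorization}\label{app}

We prove Proposition \ref{prop:medium}. Property (ii) will follow from the next lemma.

\begin{lemma}\label{lem:LD}
Let $(\Lambda_Q)$ be a stationary family of nonnegative random variables with finite range of dependence. Set $\beta=1/(d\theta)$ and assume that $\E\exp(2c\Lambda_Q^{2\beta})<\infty$ for some $c>0$. Then $[\Lambda]<\infty$ almost surely.
\end{lemma}

\begin{proof}
Let $Z_1,\dots,Z_m$ be independent copies of $\Lambda_Q^2$. For a large constant $b$, we have $\max_jZ_j\le bm$ outside an event of probability $Ce^{-4m^\beta}$. Let $\lambda=c(bm)^{\beta-1}$. Since $\beta<1$, we have $\lambda Z_j\le cZ_j^\beta$ when $Z_j\le bm$. Thus
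\[
\E\exp\big(\lambda Z_j\one_{Z_j\le bm}\big)\le1+\lambda\,\E\big[Z_je^{cZ_j^\beta}\big]\le e^{C\lambda}.
\]
By the Markov inequality, $\mathbb P(\sum_jZ_j>b'm)\le Ce^{-4m^\beta}$ for a large constant $b'$.

Split $\Z^d$ into finitely many classes on which the variables are independent. For $x\in\Z^d$, $N\in\mathbb N$ and a large constant $C'$, we get
\[
\mathbb P\Big(\int_{B(x,N)}\Lambda^2>C'N^d\Big)\le Ce^{-4N^{1/\theta}}.
\]
There are at most $Ce^{dN^{1/\theta}}$ points $x\in\Z^d$ with $\ell(x)\le N$, so the Borel--Cantelli lemma applies. Any ball in the definition of $[\Lambda]$ is contained in one of these balls with a comparable radius.
\end{proof}

\medskip
\noindent\textbf{Dimension one.} We split the noise at a frequency that depends on the position, and we put only the rough part in the exponential. Such splittings come from \cite{GH}, and they are combined with the exponential transform in \cite{MZ2}.

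Let $G_j$ be $1$ plus the Hölder seminorm of exponent $\frac13$ of $W$ on $[j,j+1]$. These variables are independent and identically distributed, with Gaussian tails by Fernique's theorem. On $[j,j+1]$, let $W^\flat$ be the piecewise linear interpolation of $W$ with $\lceil G_j^{3/4}\rceil$ equal steps, and let $q=W-W^\flat$. The function $q$ is continuous, and on $[j,j+1)$ we have
\[
|q|\le G_j^{3/4},\qquad|(W^\flat)'|\le2G_j^{3/2}.
\]
Set $\Lambda=4G_j^{3/2}$ on this interval, and
\[
\varphi(x)=\exp\int_0^xq,\qquad P=\Lambda+(W^\flat)'-q^2.
\]
Then $Df=f'-qf$, $q^2\le\frac14\Lambda$ and $1\le\frac14\Lambda\le P\le\frac32\Lambda$. Expanding $\int Df\,\overline{Dg}$ gives (i), and the first part of (iii) follows from these bounds. Since $\beta=\frac23$, the variable $\Lambda^{2\beta}$ is a multiple of $G_j^2$, and Lemma \ref{lem:LD} gives (ii).

For the second part of (iii), let $\eta_N$ be an even mollifier at scale $1/N$, supported in $[-1/N,1/N]$. Let $k_N$ be the compactly supported primitive of the Dirac mass minus $\eta_N$. It is odd and bounded. Set $X_N=k_N*W$ and $Y_N=\eta_N'*W$, so that $X_N'=W-\eta_N*W$ and $\xi=X_N''+Y_N$. By Fernique's theorem and the Borel--Cantelli lemma, the Hölder seminorm of exponent $\frac{11}{24}$ of $W$ on $[y-1,y+1]$ is at most $C\log^{1/2}(e+|y|)$ for all $y$. This is at most $CN^{1/3}$ for $y\in B(x,6N)$ and $N\ge\ell(x)$. On this ball we obtain
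\[
N^2|X_N|+N|X_N'|+|Y_N|\le CN^{1-\frac{11}{24}+\frac13}=CN^{\frac78}.
\]

\medskip
\noindent\textbf{Dimension two.} For $j\in\Z^2$, let $-\mu_j$ be the infimum of $\langle Hf,f\rangle$ over $f\in e^XH^1_0(j+(-1,1)^2)$ with $\|f\|=1$. The family $(\mu_j)$ is stationary, with finite range of dependence because $G$ has compact support. By \eqref{XY}, the coefficients $e^{2X}$ and $b$ of \eqref{form2} are uniform limits in probability of their regularized versions on this square. Hence $-\mu_0$ is the limit in probability of the lowest Dirichlet eigenvalue of $-\Delta+\xi_\sigma+c_\sigma$.

We use the following result of Labbé \cite{Labbe}, see also \cite{CvZ}: on a square, the lowest eigenvalue $\lambda_1$ of the renormalized Dirichlet operator is the limit in probability of the regularized ones, and it satisfies $\mathbb P(\lambda_1<-a)\le e^{-ca}$ for some $c>0$ and all large $a$. A different choice of renormalization constants only shifts $\lambda_1$ by a deterministic amount. So the positive part $\mu_j^+$ has an exponential moment.

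Take a smooth periodic partition $\sum_j\eta_j^2=1$ with $\eta_j$ supported in $j+(-1,1)^2$. For compactly supported $f\in\Hl$, formula \eqref{form2} gives
\[
\langle Hf,f\rangle=\sum_j\langle H(\eta_jf),\eta_jf\rangle-\sum_j\|f\nabla\eta_j\|^2\ge-\int\Big(C_2+\sum_j\mu_j^+\eta_j^2\Big)|f|^2
\]
with a deterministic constant $C_2$. Let $\Lambda_Q$ be $1+C_2$ plus the maximum of $\mu_j^+$ over the four corners $j$ of $Q$. Then $\langle Af,f\rangle\ge\|f\|^2$. Since $\beta=\frac12$, Lemma \ref{lem:LD} gives (ii).

It remains to factorize $A$, which we do by the Allegretto--Piepenbrink argument, see \cite{Agmon}. In terms of $e^{-X}f$, the operator $A$ is, on every ball, a uniformly elliptic operator in divergence form. Its coefficients $e^{2X}$ and $b$ are Hölder continuous and its zeroth order coefficient is bounded. By the Gårding inequality and the bound $A\ge1$, it is coercive on $e^XH^1_0(B(0,k))$. Let $\varphi_k$ be the solution in this space of $A\varphi_k=\one_{k-1<|x|<k}$. Testing against its negative part gives $\varphi_k\ge0$, and the weak Harnack inequality gives $\varphi_k>0$. By the Harnack inequality and the interior $C^{1,\alpha}$ estimates \cite[Chapter 8]{GT}, a subsequence of $e^{-X}\varphi_k/\varphi_k(0)$ converges in $C^1_{\rm loc}$. We obtain $\varphi>0$ with $e^{-X}\varphi\in C^1$ and $A\varphi=0$. In particular $\Hl=\varphi H^1_{\rm loc}$. For smooth $f$ and $g$ with $g$ compactly supported, \eqref{form2} gives
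\[
\langle A(\varphi f),\varphi g\rangle=\int\varphi^2\nabla f\cdot\nabla\bar g+\langle A\varphi,\varphi\bar fg\rangle=\int\varphi^2\nabla f\cdot\nabla\bar g.
\]
By density, this proves (i) with $P=0$. \qed

\end{document}
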